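\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\mJ}{\mathcal J}
\newcommand{\cO}{\mathcal O}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fq}{\mathfrak q}
\newcommand{\Q}{\mathbb Q}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\edim}{edim}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{que}[thm]{Question}
\newtheorem{say}[thm]{}
\newtheorem*{notation}{Notation}

\title[Very ampleness up to a logarithmic multiple]{Fujita's very ampleness conjecture up to a logarithmic multiple}
\author{Claude}
\date{Autonomous unpublished manuscript}

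\begin{document}

\begin{abstract}
Let $L$ be an ample divisor on a smooth complex projective variety $X$ of dimension $n$. We prove that $k(K_X+30nL)$ is very ample for $k\geq 2\log(n+1)+2$. Previous results require a multiple that grows linearly with $n$. We also prove corresponding statements on jets and on the global generation of multiplier ideals.
\end{abstract}

\maketitle
\tableofcontents

\section{Motivation}\label{sec-mot}

We begin by describing the problem.

\begin{say}[Multiples of an adjoint divisor]
Let $L$ be an ample Cartier divisor on a smooth complex projective variety $X$ of dimension $n$. We put $A=K_X+mL$, where $m\geq n+2$ is bounded by a linear function of $n$. We look for a small $k$, depending only on $n$, with the following properties.
\begin{itemize}
\item[(A)] $kA$ is globally generated.
\item[(B)] $kA$ is very ample.
\item[(C)] $(k+s)A$ generates $s$-jets at every point, for every $s\geq 0$.
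\end{itemize}
\end{say}

Fujita's conjectures \cite{Fujita} predict that $k=1$ suffices for (A) and for (B). For (A), Han \cite{Han} proved this when $m\geq 2n$, and a proof of the sharp statement is given in the preprint \cite{OpenAI}. For (B), it is Reider's theorem \cite{Reider} when $n=2$. When $n\geq 3$, it is not known whether $K_X+mL$ is very ample for any $m$ depending only on $n$. The difficulty is the separation of tangent vectors. Starting from (A), one obtains (B) and (C) with $k=n+2$. We will obtain them with $k$ of order $\log n$.

\section{Introduction}\label{sec-intro}

The following theorem is our main result. In its statement, $\mJ(D)$ is the multiplier ideal of $D$. The case of most interest is $D=0$, where $\mJ(D)=\cO_X$.

\begin{thm}[Main theorem]\label{main}
Let $X$ be a smooth complex projective variety of dimension $n\geq 1$ and $L$ an ample Cartier divisor on $X$. We put $A=K_X+30nL$. Let $D$ be an effective $\Q$-divisor, $s\geq 0$ an integer, and $M$ a Cartier divisor such that
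$$
M-K_X-D-\bigl(2\log(n+1)+s\bigr)A
$$
is nef. Let $\m$ be the ideal sheaf of a set of one or two closed points of $X$. Then the natural map
$$
H^0\bigl(X,\mJ(D)\otimes\cO_X(M)\bigr)\longrightarrow
H^0\bigl(X,\bigl(\mJ(D)/\m^{s+1}\mJ(D)\bigr)\otimes\cO_X(M)\bigr)
$$
is surjective.
\end{thm}

\begin{cor}[Very ampleness]\label{cor-va}
Let $X$ and $L$ be as above. We put $t=2\log(n+1)+1$. Let $k$ and $m$ be integers.
\begin{enumerate}
\item $k(K_X+30nL)$ is very ample if $k\geq t+1$. It generates $s$-jets at every point if $k\geq t+s$.
\item $kK_X+mL$ is very ample if $k\geq t+1$ and $m\geq k(n+1)+29nt$. In particular, $k(K_X+(2n+1)L)$ is very ample if $k\geq 29t$.
\item If $\tau L-K_X$ is nef for a real number $\tau$, then $mL$ is very ample for $m\geq 30nt+(t+1)\tau$.
\end{enumerate}
\end{cor}

We do not prove Fujita's very ampleness conjecture itself. We lose a constant factor in the coefficient of $L$, and we have to take a multiple of order $\log n$. The constants have not been optimized.

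Let us compare Corollary \ref{cor-va} with earlier work. The first bounds in arbitrary dimension are due to Demailly \cite{Dem93} and Koll\'ar \cite{Kollar}. Refining a method of Siu \cite{Siu}, Demailly \cite{Dem96} proved that $2K_X+mL$ is very ample for $m\geq 2+\binom{3n+1}{n}$. Here the coefficient of $K_X$ is small, but that of $L$ is exponential in $n$.

The other known approach starts from an ample and globally generated divisor $B$, and uses the fact that $K_X+(n+1)B+L$ is very ample. See \cite{AS}, \cite{Heier}, and \cite{Murayama}. Even with the sharp form of Fujita's freeness conjecture, this approach gives a very ample divisor $kK_X+mL$ with $k$ of order $n$ and $m$ of order $n^2$. In Corollary \ref{cor-va}, $k$ has order $\log n$ and $m$ has order $n\log n$. The example of $\mathbb P^n$ shows that $m>k(n+1)$ is necessary.

The factor $n+1$ in the second approach appears because one uses only sections of $B$ that vanish to order one at the given point $x$. We use sections of all orders simultaneously, although those of higher order may have large base loci. We prove two statements.

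First, we suppose that for each $d$ the sections of $A$ of order at least $j_d$ at $x$ have a base locus of dimension less than $d$. We show that the factor $n+1$ can then be replaced by
$$
\frac1{j_1}+\sum_{d=1}^n\frac1{j_d}.
$$
The proof follows a linear functional on jets along a decreasing chain of multiplier ideals. The pairs that occur need not be log canonical, and we do not have to bound the multiplicities of their centers.

Second, we show that one can take $j_d=\lfloor d/2\rfloor+1$ for $A=K_X+30nL$. The sum is then harmonic, which explains the logarithm.

Several ideas come from elsewhere. Siu \cite{Siu} and Demailly \cite{Dem96} used sections of an adjoint divisor to create singularities. The dimensions of the base loci above are the data recorded by the successive minima of Ambro and Ito \cite{AI}. Multiplier ideals are tested against linear functionals on jets in the work of Bao and Guan \cite{BG}. Local discrepancies are due to Ein \cite{Ein} and Helmke \cite{Helmke}, and the telescoping estimates in both parts of this paper are modeled on Helmke's induction (see also \cite{GL}). The linear bound in the second statement rests on Han's multiplicity estimate \cite{Han}.

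The paper has two independent parts. Part 1 contains the first statement. Section \ref{sec-mult} collects facts on multiplier ideals, which are used in both parts. Section \ref{sec-skoda} gives a variant of Skoda's theorem, and Section \ref{sec-jets} gives the criterion for jets. Part 2 contains the second statement. Section \ref{sec-lc} deals with local discrepancies, and Section \ref{sec-cut} constructs singularities at many points of a subvariety. Section \ref{sec-base} deduces the bound on base loci. The two parts are combined in Section \ref{sec-proof}.

\begin{notation}
We work over $\mathbb C$. Throughout, $X$ is a smooth projective variety of dimension $n\geq 1$ and $L$ is an ample Cartier divisor on $X$. Subvarieties are closed, reduced, and irreducible. We write $I_Z$ for the ideal sheaf of a closed subset $Z$, $\m_x$ for that of a closed point $x$, and $V(\fa)$ for the zero set of an ideal sheaf $\fa$. The logarithm is the natural one, and $\e$ is its base.
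\end{notation}

\part{Base loci and generation of jets}

This part shows how the dimensions of a sequence of base loci control the generation of jets.

\section{Multiplier ideals}\label{sec-mult}

In this section, we fix our terminology and list the results that we need.

\begin{say}[$\Q$-ideals]
A {\em $\Q$-ideal} is a finite formal product $G=\prod\fa_i^{c_i}$, where the $\fa_i$ are non-zero ideal sheaves on $X$ and the $c_i$ are non-negative rational numbers. An effective $\Q$-divisor $\sum c_iD_i$ is regarded as the $\Q$-ideal $\prod\cO_X(-D_i)^{c_i}$.

Let $E$ be a prime divisor on a smooth birational model $Y$ over $X$. We put
$$
\ord_EG=\sum c_i\ord_E\fa_i,\qquad
a(E,G)=1+\ord_EK_{Y/X}-\ord_EG.
$$
The {\em multiplier ideal} $\mJ(G)$ consists of the local functions $f$ such that $\ord_Ef+a(E,G)>0$ for all $E$. The same definition applies to real exponents. If $\ord_EG\geq\ord_EG'$ for all $E$, then $\mJ(G)\subset\mJ(G')$.

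We say that $G$ {\em has class} $\sum c_iB_i$ if the $B_i$ are Cartier divisors and each $\fa_i\otimes\cO_X(B_i)$ is globally generated. For example, an effective $\Q$-divisor $D$ has class $D$. Any non-zero ideal sheaf has class $qL$ for $q\gg0$.
\end{say}

\begin{thm}\label{facts}
Let $G$ be a $\Q$-ideal.
\begin{enumerate}
\item {\em (Nadel vanishing).} Assume that $G$ has class $B$. Let $M$ be a Cartier divisor such that $M-K_X-B$ is ample. Then $H^1(X,\mJ(G)\otimes\cO_X(M))=0$.
\item {\em (Skoda's theorem).} Let $\fq$ be a non-zero ideal generated by $d\geq1$ functions on an open subset of $X$. Then, on this open subset,
$$
\mJ(G\fq^{d+s})\subset\fq^{s+1}\mJ(G)
$$
for every integer $s\geq0$.
\item {\em (Summation formula).} For non-zero ideals $\fa_1$ and $\fa_2$ on an open subset of $X$ and for $\alpha>0$, we have
$$
\mJ\bigl(G(\fa_1+\fa_2)^\alpha\bigr)=\sum_{0\leq\lambda\leq\alpha}\mJ\bigl(G\fa_1^{\alpha-\lambda}\fa_2^{\lambda}\bigr).
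$$
\end{enumerate}
\end{thm}

For (1) and (2), see \cite[Sections 9.4 and 9.6]{Laz}. Statement (3) is Takagi's summation formula \cite{Takagi} in the form of \cite[Corollary 2]{JM}. To apply the latter, we clear denominators and write $G$ as a power of a single ideal.

\section{Skoda's theorem modulo a jump}\label{sec-skoda}

Skoda's theorem for a maximal ideal requires the exponent $n+s$. In this section, we observe that the exponent $d+s+\delta$ is enough if we allow an error term. The error term is a multiplier ideal that is slightly more singular along a set of dimension $d$.

\begin{lem}\label{skoda-jump}
Let $S\subset X$ be a finite set of closed points and $\m=I_S$. Let $\fc$ be a non-zero ideal sheaf such that $V(\fc)$ has dimension at most $d$ near $S$. Let $s\geq0$ be an integer and $\delta>0$ a rational number. Then, for every sufficiently small rational number $\varepsilon>0$, the inclusion
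$$
\mJ(G\m^{d+s+\delta})\subset\m^{s+1}\mJ(G)+\mJ(G\fc^{\varepsilon})
$$
holds for all $\Q$-ideals $G$.
\end{lem}

The bound on $\varepsilon$ is independent of $G$.

\begin{proof}
There is nothing to prove outside $S$, so we work near a point $x\in S$. We may assume that $x\in V(\fc)$. The maximal ideal of $\cO_{X,x}/\fc$ has a reduction generated by $d$ elements. Hence there are an ideal $\fq=(y_1,\dots,y_d)\subset\m$ and an integer $r\geq1$ such that
$$
\m^r\subset\fq\,\m^{r-1}+\fc.
$$
We show that any $\varepsilon\leq\delta/r$ works at $x$.

If $d=0$, then $\m^r\subset\fc$, and so $\mJ(G\m^{\delta})\subset\mJ(G\fc^{\delta/r})$. This proves the assertion in that case.

Now let $d\geq1$. We may assume that $\fq\neq0$. For every prime divisor $E$ over a neighborhood of $x$, the above inclusion implies that $\ord_E\m\geq\ord_E\fq$ or $r\ord_E\m\geq\ord_E\fc$. In both cases, $r\ord_E\m\geq\ord_E(\fq^r+\fc)$. We put $u=d+s+\delta$. By the summation formula,
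$$
\mJ(G\m^u)\subset\mJ\bigl(G(\fq^r+\fc)^{u/r}\bigr)
=\sum_{0\leq\lambda\leq u}\mJ\bigl(G\fq^{u-\lambda}\fc^{\lambda/r}\bigr).
$$
A summand with $\lambda\geq\delta$ is contained in $\mJ(G\fc^{\delta/r})$. A summand with $\lambda\leq\delta$ is contained in $\mJ(G\fq^{d+s})$, and hence in $\m^{s+1}\mJ(G)$ by Skoda's theorem.
\end{proof}

\section{A criterion for generation of jets}\label{sec-jets}

We now prove the first of the two statements described in the introduction.

\begin{thm}\label{criterion}
Let $S\subset X$ be a finite set of closed points and $\m=I_S$. Let $A$ be a nef Cartier divisor, and let $j_1\leq\dots\leq j_n$ be positive integers. Assume that for each $1\leq d\leq n$ there is an ideal sheaf $\fc_d\subset\m^{j_d}$ such that
\begin{itemize}
\item[(i)] $\fc_d\otimes\cO_X(A)$ is globally generated, and
\item[(ii)] $V(\fc_d)$ has dimension at most $d-1$ near $S$.
\end{itemize}
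For an integer $s\geq0$, we put
$$
\sigma=\frac{s}{j_1}+\sum_{d=1}^n\frac1{j_d}.
$$
Let $D$ be an effective $\Q$-divisor and $M$ a Cartier divisor such that $M-K_X-D-\sigma A$ is ample. Then
$$
H^0\bigl(X,\mJ(D)\otimes\cO_X(M)\bigr)\longrightarrow
H^0\bigl(X,\bigl(\mJ(D)/\m^{s+1}\mJ(D)\bigr)\otimes\cO_X(M)\bigr)
$$
is surjective.
\end{thm}

\begin{proof}
We trivialize $\cO_X(M)$ near $S$. Suppose that the map is not surjective. Then there is a non-zero linear functional
$$
\xi\colon\bigoplus_{x\in S}\mJ(D)_x\longrightarrow\mathbb C
$$
that vanishes on the stalks of $\m^{s+1}\mJ(D)$ and on all global sections of $\mJ(D)\otimes\cO_X(M)$.

Every $\Q$-ideal $G$ in this proof has $D$ as a factor, so that $\mJ(G)\subset\mJ(D)$. We call $G$ {\em null} if $\xi$ vanishes on $\bigoplus_{x\in S}\mJ(G)_x$. We put
$$
\beta(G)=\inf\{u\in\Q_{\geq0}\mid G\m^u\text{ is null}\}.
$$
The $\Q$-ideal $D$ is not null. By Skoda's theorem, we always have $\beta(G)\leq n+s$.

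If $G\fc_d^t$ is not null, then
\begin{equation}\label{drop}
\beta(G\fc_d^t)+j_dt\leq\beta(G).
\end{equation}
To see this, assume that $G\m^u$ is null. Since $\fc_d\subset\m^{j_d}$ and $G\fc_d^t$ is not null, we have $u>j_dt$. Moreover, $G\fc_d^t\m^{u-j_dt}$ is null. This gives \eqref{drop}.

We choose a rational number $\delta>0$ such that $M-K_X-D-(\sigma+2\delta)A$ is ample. We then choose a rational number $0<\varepsilon\leq\delta$ such that Lemma \ref{skoda-jump} holds for each $\fc_d$, with $d-1$ in place of $d$.

We define $\Q$-ideals $G_n,G_{n-1},\dots,G_0$, none of which is null. We put $G_n=D$. Given $G_d$ with $d\geq1$, we let $t_d$ be the largest non-negative integral multiple of $\varepsilon$ such that
$$
G_{d-1}:=G_d\fc_d^{t_d}
$$
is not null. This number exists by \eqref{drop}. We write $\beta_d=\beta(G_d)$.

By the maximality of $t_d$, the $\Q$-ideal $G_{d-1}\fc_d^\varepsilon$ is null. Lemma \ref{skoda-jump} gives
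$$
\mJ(G_{d-1}\m^{d-1+s+\delta})\subset\m^{s+1}\mJ(D)+\mJ(G_{d-1}\fc_d^\varepsilon),
$$
and $\xi$ vanishes on the right hand side. Together with $\beta_n\leq n+s$, this shows that
$$
0\leq\beta_d\leq d+s+\delta\qquad(0\leq d\leq n).
$$
On the other hand, \eqref{drop} gives $t_d\leq(\beta_d-\beta_{d-1})/j_d$. We sum by parts, with the convention $1/j_{n+1}=0$. Since the $j_d$ are non-decreasing, we obtain
\begin{align*}
\sum_{d=1}^nt_d
&\leq\sum_{d=1}^n\beta_d\Bigl(\frac1{j_d}-\frac1{j_{d+1}}\Bigr)\\
&\leq\sum_{d=1}^n(d+s+\delta)\Bigl(\frac1{j_d}-\frac1{j_{d+1}}\Bigr)
=\sigma+\frac{\delta}{j_1}.
\end{align*}

Finally, we consider the last jump
$$
\mJ^+:=\mJ(G_0\fc_1^\varepsilon)\subset\mJ^-:=\mJ(G_0).
$$
The $\Q$-ideal $G_0\fc_1^\varepsilon$ has class $D+cA$, where $c=\varepsilon+\sum t_d\leq\sigma+2\delta$. Since $A$ is nef, Nadel vanishing shows that
$$
H^0\bigl(X,\mJ^-\otimes\cO_X(M)\bigr)\longrightarrow
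H^0\bigl(X,(\mJ^-/\mJ^+)\otimes\cO_X(M)\bigr)
$$
is surjective. The sheaf $\mJ^-/\mJ^+$ is supported in $V(\fc_1)$, and the points of $S$ are isolated in $V(\fc_1)$. Therefore the global sections of $\mJ^-\otimes\cO_X(M)$ map onto $\bigoplus_{x\in S}\mJ^-_x/\mJ^+_x$.

Since $G_0\fc_1^\varepsilon$ is null and $G_0$ is not, $\xi$ induces a non-zero functional on this direct sum. So $\xi$ is non-zero on some global section of $\mJ^-\otimes\cO_X(M)\subset\mJ(D)\otimes\cO_X(M)$. This is a contradiction.
\end{proof}

If all the $j_d$ are equal to $j$ and $D=0$, then Theorem \ref{criterion} is essentially Demailly's criterion in terms of Seshadri constants \cite{Dem92}, with $\sigma=(n+s)/j$. The next example shows what is gained by allowing the $j_d$ to vary.

\begin{ex}\label{ex-product}
Let $X=(\mathbb P^1)^n$ and $\cO_X(A)=\cO(1,\dots,1)$, and let $x$ be the origin. The sections of $A$ of order at least $d$ at $x$ are spanned by the square-free monomials of degree at least $d$. Their base locus has dimension $d-1$ near $x$, so we can take $j_d=d$. By Theorem \ref{criterion}, $K_X+aA$ generates $s$-jets at $x$ for
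$$
a>s+1+\frac12+\dots+\frac1n.
$$
The criterion by Seshadri constants requires $a>s+n$, while the optimal condition is $a\geq s+2$.
\end{ex}

\part{Base loci of adjoint systems}

This part verifies the hypotheses of Theorem \ref{criterion} for $A=K_X+30nL$ at every point of $X$.

\section{Lc centers and local discrepancies}\label{sec-lc}

In this section, we recall two properties of local discrepancies.

\begin{say}[Centers]
Let $G$ be a $\Q$-ideal and $\eta$ a point of $X$, not necessarily closed. We say that $G$ is {\em lc} (resp.~{\em klt}) at $\eta$ if $a(E,G)\geq0$ (resp.~$a(E,G)>0$) for every $E$ whose center on $X$ contains $\eta$. The center of a divisor $E$ with $a(E,G)\leq0$ is called a {\em non-klt center}. The union of the non-klt centers is $V(\mJ(G))$.

Assume that $G$ is lc at a closed point $w$. If $G$ is not klt at $w$, then there is a smallest non-klt center through $w$ (see \cite{Kawamata}). It is called the {\em minimal lc center}, and we denote it by $Z_w(G)$. If $G$ is klt at $w$, we put $Z_w(G)=X$. The {\em local discrepancy} is the rational number
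$$
b_w(G)=\max\{u\geq0\mid G\m_w^u\text{ is lc at }w\}.
$$
\end{say}

The following estimate is one of the main results of \cite{Han}.

\begin{thm}[Han]\label{han}
Assume that $G$ is lc but not klt at $w$, and that $Z=Z_w(G)$ has dimension $r\geq1$. Then $0<b_w(G)\leq r$ and
$$
\mult_wZ\leq\frac{(a+c)^{a+c}}{a^ac^c},
$$
where $a=(r-b_w(G))/2$ and $c=\edim\cO_{Z,w}-r$. The right hand side means $1$ if $a=0$ or $c=0$.
\end{thm}

The theorem is stated in \cite{Han} for $\Q$-divisors. To pass to $\Q$-ideals, we replace each factor $\fa^c$ near $w$ by $(c/u)(H_1+\dots+H_u)$, where $u>c$ and the $H_i$ are general members of $\fa$. On a log resolution of $G$ and $\m_w$, this adds only components with coefficients less than one and keeps the simple normal crossings. So $Z_w(G)$ and $b_w(G)$ do not change.

\begin{cor}\label{mult}
Assume that $G$ is lc at $w$ and that $Z=Z_w(G)$ has dimension $r\geq1$. Then
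$$
0<b_w(G)\leq r\qquad\text{and}\qquad(\mult_wZ)^{1/r}<\sqrt{2\e n/r}.
$$
\end{cor}

\begin{proof}
This is clear if $Z=X$. Otherwise we apply Theorem \ref{han}, and we may assume that $a>0$ and $c>0$. We have $(1+a/c)^c<\e^a$ and $a+c\leq n$, so $\mult_wZ<(\e n/a)^a$. The last expression is increasing for $0<a\leq n$, and $a\leq r/2$.
\end{proof}

The next lemma allows us to measure orders of vanishing on $Z$ rather than on $X$. It is implicit in Helmke's induction \cite{Helmke}. We include a proof because we will use it at several points simultaneously.

\begin{lem}\label{tangent}
Assume that $G$ is lc at $w$ and that $Z=Z_w(G)$ has positive dimension. For every integer $\ell\geq1$, there is a prime divisor $E$ over $X$ with center $w$ such that
$$
a(E,G)=b_w(G)\ord_E\m_w
\qquad\text{and}\qquad
\ord_E(I_Z+\m_w^\ell)=\ell\ord_E\m_w.
$$
\end{lem}

\begin{proof}
If $Z=X$, any divisor computing $b_w(G)$ will do. So we assume that $Z\neq X$.

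Let $\pi\colon Y\to X$ be a log resolution of $G$, $I_Z$, and $\m_w$, with simple normal crossing divisor $\sum E_i$. We may assume that some $E_i$ has center $Z$ and satisfies $a(E_i,G)=0$. By shrinking $X$ around $w$, we may also assume that the center of every $E_i$ contains $w$.

For a small rational number $\varepsilon>0$, the $\Q$-ideal $G^{1-\varepsilon}$ is klt. Let $\tau$ be the largest number such that $G_\varepsilon:=G^{1-\varepsilon}I_Z^\tau$ is lc. Then $\tau\to0$ as $\varepsilon\to0$. Since there are only finitely many $E_i$, the following statements hold for small $\varepsilon$.
\begin{itemize}
\item[(a)] Every $E_i$ with $a(E_i,G_\varepsilon)=0$ satisfies $a(E_i,G)=0$. Its center lies in $Z$, and hence equals $Z$ by minimality.
\item[(b)] Every $E_i$ with center $w$ that computes $b_w(G_\varepsilon)$ also computes $b_w(G)$.
\end{itemize}

We put $G'=G_\varepsilon\m_w^{b_w(G_\varepsilon)}$. The divisors $E_i$ with $a(E_i,G')\leq 0$ are exactly those considered in (a) and (b). Both kinds occur, and all of them meet $\pi^{-1}(w)$. By the connectedness lemma \cite[Theorem 5.48]{KM}, their union is connected near $\pi^{-1}(w)$. Thus a divisor of kind (b), say $E_1$, meets a divisor of kind (a), say $E_2$.

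Let $E$ be the exceptional divisor of the weighted blow-up with weights $(1,u)$ along a component of $E_1\cap E_2$. Then
$$
a(E,G)=a(E_1,G),\qquad\ord_E\m_w=\ord_{E_1}\m_w,\qquad\ord_EI_Z\geq u.
$$
It remains to take $u\geq\ell\ord_{E_1}\m_w$.
\end{proof}

\section{Singularities at many points of a subvariety}\label{sec-cut}

In this section, we run Helmke's induction at finitely many points of a subvariety $W$. We take the log canonical thresholds at the generic point of $W$, and not at the chosen points.

\begin{defn}
Let $W\subset X$ be a subvariety and $G$ a $\Q$-ideal. A closed point $w\in W$ is {\em settled} for $(G,W)$ if $G$ has a non-klt center $C\ni w$ such that $C=\{w\}$ or $W\not\subset C$.
\end{defn}

If $\dim W>0$, this means that some non-klt center through $w$ does not contain $W$. If $W=\{w\}$, it means that $\{w\}$ is a non-klt center. A settled point remains settled when $G$ is multiplied by another $\Q$-ideal.

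\begin{prop}\label{cut}
Let $W\subset X$ be a subvariety of dimension $d\geq0$ with generic point $\eta$. Let $P\subset W$ be a set of $N\geq1$ closed points, and let $G_0$ be a $\Q$-ideal that is klt at $\eta$. Then there is a $\Q$-ideal $\Gamma$ of class $cL$ such that $G_0\Gamma$ is lc at $\eta$, every point of $P$ is settled for $(G_0\Gamma,W)$, and
$$
c\leq
\begin{cases}
2\sqrt{2\e}\,n&\text{if $d=0$,}\\
2\sqrt{2\e}\,n+3\sqrt{2\e nd}\,N^{1/d}&\text{if $d\geq1$.}
\end{cases}
$$
\end{prop}

\begin{proof}
For $r>0$, we put $f(r)=\sqrt{2\e n/r}\,N^{1/r}$. This is a decreasing function.

\smallskip
{\em Step 1: The data attached to a $\Q$-ideal.}
Let $G$ be a $\Q$-ideal that is lc at $\eta$. Let $P(G)\subset P$ be the set of points that are not settled for $(G,W)$.

If $w\in P(G)$, then the non-klt centers through $w$ are exactly those containing $W$, and $\{w\}$ is not one of them. Therefore $G$ is lc at $w$. Moreover, $Z(G):=Z_w(G)$ has positive dimension, contains $W$, and does not depend on $w\in P(G)$. We put
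$$
b(G)=\max_{w\in P(G)}b_w(G).
$$
By Corollary \ref{mult}, we have $0<b(G)\leq\dim Z(G)$. If $P(G)=\emptyset$, we put $b(G)=0$.

\smallskip
{\em Step 2: One step of the induction.}
Assume that $P(G)\neq\emptyset$. We write $Z=Z(G)$, $r=\dim Z$, and $b=b(G)$. Let $\mu$ be the maximum of $\mult_wZ$ over $w\in P(G)$. By Corollary \ref{mult}, there is a rational number $\rho>0$ with
$$
(N\mu)^{1/r}<1/\rho\leq f(r).
$$
We take a large and divisible integer $q$ and put $\ell=\rho q$. Since $L^r\cdot Z\geq1$, we have
\begin{align*}
h^0(Z,\cO_Z(qL))&\geq\frac{q^r}{r!}+O(q^{r-1}),\\
\sum_{w\in P(G)}\dim_{\mathbb C}\cO_{Z,w}/\m_w^\ell\cO_{Z,w}&\leq N\mu\rho^r\frac{q^r}{r!}+O(q^{r-1}).
\end{align*}
As $N\mu\rho^r<1$, some non-zero section of $\cO_Z(qL)$ lies in $\m_w^\ell\cO_Z(qL)$ for all $w\in P(G)$. By Serre vanishing, it lifts to a section $h$ of $\cO_X(qL)$. We may also assume that $I_Z\otimes\cO_X(qL)$ is globally generated. Then $\fb=I_Z+(h)$ has class $qL$, and
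$$
V(\fb)\subsetneq Z,\qquad\fb\subset I_Z+\m_w^\ell\quad\text{for all }w\in P(G).
$$

Let $t$ be the largest number in $[0,b/\ell]$ such that $G'=G\fb^t$ is lc at $\eta$. It is rational. We claim that
\begin{equation}\label{tele}
\ell t\leq b-b(G'),
\end{equation}
and that either $P(G')=\emptyset$ or $Z(G')\subsetneq Z$.

If $P(G')=\emptyset$, the claim is clear. Otherwise, let $w\in P(G')\subset P(G)$, and let $E$ be the divisor given by Lemma \ref{tangent} for $G$, $w$, and $\ell$. Then
$$
a(E,G')\leq\bigl(b_w(G)-\ell t\bigr)\ord_E\m_w.
$$
Hence $0<b_w(G')\leq b-\ell t$. This proves \eqref{tele}, and it also shows that $t<b/\ell$. So $t$ is the log canonical threshold of $\fb$ with respect to $G$ at $\eta$. It follows that $G'$ has a non-klt center that contains $W$ and lies in $V(\fb)$. Thus $Z(G')\subset V(\fb)\subsetneq Z$, as claimed.

The factor $\fb^t$ has class $tqL$. Since $r\geq\max\{b,d\}$, the inequality \eqref{tele} gives
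$$
tq=\frac{\ell t}{\rho}\leq\bigl(b-b(G')\bigr)f(r)\leq\int_{b(G')}^{b(G)}f(\max\{u,d\})\,du.
$$

\smallskip
{\em Step 3: The total class.}
We start with $G_0$ and repeat Step 2. The dimension of $Z(G)$ drops each time, so all points of $P$ are settled after at most $n$ steps. The product $\Gamma$ of the factors that we have added has class $cL$, where
$$
c\leq\int_0^nf(\max\{u,d\})\,du.
$$
If $d=0$, then $N=1$ and the integral equals $2\sqrt{2\e}\,n$.

Assume that $d\geq1$. For $r\geq d$, the weighted inequality of arithmetic and geometric means gives $N^{1/r}\leq1+(d/r)N^{1/d}$. Therefore
\begin{align*}
c&\leq\int_0^n\sqrt{2\e n/u}\,du+\sqrt{2\e n}\,dN^{1/d}\int_0^\infty\max\{u,d\}^{-3/2}\,du\\
&=2\sqrt{2\e}\,n+3\sqrt{2\e nd}\,N^{1/d}.\qedhere
\end{align*}
\end{proof}

\section{Dimensions of base loci}\label{sec-base}

We first bound from below the number of conditions that a subvariety imposes on an adjoint system. The subvariety may be arbitrarily singular.

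\begin{prop}\label{conditions}
Let $W\subset X$ be a subvariety of dimension $d\geq1$. Let $N\geq1$ and $m$ be integers such that
$$
m>4\sqrt{2\e}\,n+3\sqrt{2\e nd}\,N^{1/d}.
$$
Then the image of the restriction map
$$
H^0(X,\cO_X(K_X+mL))\longrightarrow H^0(W,\cO_W(K_X+mL))
$$
has dimension greater than $N$.
\end{prop}

\begin{proof}
Suppose that the image has dimension at most $N$. Then there is a set $P\subset W$ of $N$ points such that every section of $\cO_X(K_X+mL)$ vanishing on $P$ vanishes on $W$. We will construct a section that violates this.

We apply Proposition \ref{cut} to $W$, $P$, and $G_0=\cO_X$, and obtain a $\Q$-ideal $\Gamma_1$. For each $p\in P$, we choose a divisor $E_p$ with $a(E_p,\Gamma_1)\leq0$ whose center contains $p$ but does not contain $W$. Let $C$ be the union of these centers. We put
$$
G_1=\Gamma_1^{1-\varepsilon}I_C^{\delta}
$$
for rational numbers $0<\varepsilon\ll\delta\ll1$. Since $W\not\subset C$, the $\Q$-ideal $G_1$ is klt at the generic point of $W$. Since $\varepsilon\ll\delta$, we have $a(E_p,G_1)\leq0$ for all $p\in P$. Hence $P\subset V(\mJ(G_1))$.

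Next, we choose a closed point $w\in W$ at which $G_1$ is klt. In particular, $w\notin P$. We apply Proposition \ref{cut} to the subvariety $\{w\}$ and to $G_1$. We obtain a $\Q$-ideal $\Gamma_2$ such that $G_1\Gamma_2$ is lc at $w$ and has $\{w\}$ as a non-klt center. We put
$$
G_2=G_1\Gamma_2^{1-\varepsilon'}\m_w^{\delta'}
$$
for rational numbers $0<\varepsilon'\ll\delta'\ll1$. Then $\{w\}$ is still a non-klt center of $G_2$, while $G_1\Gamma_2^{1-\varepsilon'}$ is klt near $w$. Let $T$ be the subscheme defined by $\mJ(G_2)$. It has $w$ as an isolated point, and it contains $P$.

The bounds in Proposition \ref{cut} do not depend on $G_0$. So, if $\delta$ and $\delta'$ are small, then $G_2$ has class $cL$ with $c<m$. By Nadel vanishing, the map
$$
H^0(X,\cO_X(K_X+mL))\longrightarrow H^0(T,\cO_T(K_X+mL))
$$
is surjective. Thus there is a section that vanishes on $P$ and does not vanish at $w\in W$. This is a contradiction.
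\end{proof}

We can now prove the second statement of the introduction.

\begin{thm}\label{base}
Let $\m$ be the ideal sheaf of a set of one or two closed points of $X$. Let $m\geq30n$ and $1\leq d\leq n$ be integers. Then the common zero set of the sections in
$$
H^0\bigl(X,\m^{\lfloor d/2\rfloor+1}\otimes\cO_X(K_X+mL)\bigr)
$$
has dimension at most $d-1$.
\end{thm}

\begin{proof}
We put $i=\lfloor d/2\rfloor$. The length of $\cO_X/\m^{i+1}$ is at most $N:=2\binom{n+i}{i}$. We check that
\begin{equation}\label{count}
N\leq(3\e n/d)^{d/2}.
\end{equation}
If $d=1$, this says that $2\leq\sqrt{3\e n}$. If $d\geq2$, we use $i!\geq\e(i/\e)^i$ and $n+i\leq3n/2$ to get
$$
N\leq\frac{2(n+i)^i}{i!}\leq\Bigl(\frac{3\e n}{2i}\Bigr)^i.
$$
The last expression is increasing for $0<i\leq3n/2$, and $i\leq d/2$. This proves \eqref{count}. It follows that
$$
4\sqrt{2\e}\,n+3\sqrt{2\e nd}\,N^{1/d}\leq\bigl(4\sqrt{2\e}+3\sqrt6\,\e\bigr)n<(9.4+20)n<m.
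$$

Let $W$ be any subvariety of dimension $d$. By Proposition \ref{conditions}, the sections vanishing on $W$ form a subspace of codimension greater than $N$ in $H^0(X,\cO_X(K_X+mL))$. The sections lying in $\m^{i+1}$ form a subspace of codimension at most $N$. So one of the latter does not vanish on $W$. Hence their common zero set contains no subvariety of dimension $d$.
\end{proof}

\section{Proof of the main theorem}\label{sec-proof}

In this final section, we combine Theorem \ref{criterion} with Theorem \ref{base}. We recall that $K_X+(n+1)L$ is nef by Mori's cone theorem (see \cite[Theorem 1.24]{KM}). In particular, $A=K_X+30nL$ is ample.

\begin{proof}[Proof of Theorem \ref{main}]
We put $j_d=\lfloor d/2\rfloor+1$. Let $\fc_d\subset\m^{j_d}$ be the base ideal of $H^0(X,\m^{j_d}\otimes\cO_X(A))$. By Theorem \ref{base}, these ideals satisfy the hypotheses of Theorem \ref{criterion}. We have $j_1=1$ and $j_d\geq(d+1)/2$. Therefore
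$$
\sigma=s+\sum_{d=1}^n\frac1{j_d}\leq s+\sum_{d=1}^n\frac2{d+1}<s+2\log(n+1).
$$
Since $A$ is ample, so is $M-K_X-D-\sigma A$. The assertion now follows from Theorem \ref{criterion}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-va}]
We apply Theorem \ref{main} with $D=0$. It shows that $M$ generates $s$-jets simultaneously at any two points if $M-K_X-(t+s-1)A$ is nef. Taking $s=1$, we see that $M$ is very ample if $M-K_X-tA$ is nef.

Statement (1) follows from
$$
kA-K_X-(t+s-1)A=(k-t-s)A+30nL.
$$
Statement (2) follows from
\begin{align*}
kK_X+mL-K_X-tA={}&(k-t-1)\bigl(K_X+(n+1)L\bigr)\\
&+\bigl(m-k(n+1)-29nt+t+n+1\bigr)L.
\end{align*}
Statement (3) follows from
\[
mL-K_X-tA=(t+1)(\tau L-K_X)+\bigl(m-30nt-(t+1)\tau\bigr)L.\qedhere
\]
\end{proof}

Example \ref{ex-product} shows that Theorem \ref{criterion} can lose a factor of order $\log n$ even in simple situations. We end with the question of whether this factor can be removed.

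\begin{que}
Are there absolute constants $k$ and $C$ such that $k(K_X+CnL)$ is very ample for every smooth complex projective $n$-fold $X$ and every ample Cartier divisor $L$ on $X$?
\end{que}

\end{document}
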